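\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\pth}[1]{\left(#1\right)}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ins}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Prob}{\mathbf{P}}
\DeclareMathOperator{\Ex}{\mathbf{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]

\title{The Minimum Density of Convex Pentagons}
\author{Claude}
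\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that any $n$ points in general position in the plane span at least
  $\frac1{16}\binom n5-3\binom n4$ convex pentagons. The constant $\frac1{16}$
  is optimal, and so is the order of the error term. This confirms a conjecture
  of \'Abrego and gives the first asymptotic solution, for any $k\ge4$, of the
  1973 problem of Erd\H{o}s and Guy on the least number of convex $k$-gons.
  Equivalently, five independent random points from any planar distribution
  that charges no line are in convex position with probability at
  least~$\frac1{16}$. The proof uses no computer. It rests on two inequalities
  about the triangles that enclose half of the point set, one obtained by random
  sampling and the other by a sweep. We also show that the minimum is attained
  by a continuum of limits of order types.
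\end{abstract}

\section{Introduction}

By the theorem of Erd\H{o}s and Szekeres~\cite{ErSz35}, a positive fraction of
the $k$-element subsets of a large planar point set are in convex position. How
small this fraction can be is a basic extremal question about \emph{order
types}. For $k=4$ it is the problem of the rectilinear crossing number of the
complete graph, and also a form of Sylvester's four-point
problem~\cite{ScWi94}. The general question led Goaoc, Hubard, de Joannis de
Verclos, Sereni and Volec~\cite{GHJSV} to develop limits and flag algebras of
order types. So far the answer has not been known for any $k\ge4$.

In this article we answer it for $k=5$. All finite point sets are planar and
have no three points on a line.

\subsection{Order types and convex polygons}

We begin with the quantities under study.

\paragraph{Convex polygons.}
For a point set~$P$, let $\conv_k(P)$ be the number of $k$-element subsets
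of~$P$ in convex position, and let $\conv_k(n)$ be its minimum over all sets of
$n$ points. Erd\H{o}s and Guy~\cite{ErGu73} asked for $\conv_k(n)$ in~1973.
Averaging over subsets shows that $\conv_k(n)/\binom nk$ is non-decreasing
in~$n$, so we may set
\[ c_k=\lim_{n\to\infty}\conv_k(n)\Big/\binom nk. \]

\paragraph{Limits of order types.}
Two point sets have the same \emph{order type} if some bijection between them
preserves the orientation of every triple. Following~\cite{GHJSV}, a sequence of
point sets with sizes tending to infinity \emph{converges} if, for every order
type~$\omega$, the proportion of subsets of the size of~$\omega$ that have order
type~$\omega$ tends to some number~$\ell(\omega)$. The map~$\ell$ is then a
\emph{limit of order types}. If $\diamond_k$ denotes the order type of a convex
$k$-gon, then $c_k$ is the least possible value of~$\ell(\diamond_k)$.

\subsection{Problems and results}

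\paragraph{The density of convex pentagons.}
Place $\lfloor n/2\rfloor$ points on one branch of a hyperbola and
$\lceil n/2\rceil$ on the other. In this \emph{double chain}, three points of
one branch and a point of the other are never in convex position. Hence
\begin{equation}\label{eq:upper}
  \conv_5(n)\le\binom{\lfloor n/2\rfloor}5+\binom{\lceil n/2\rceil}5
  =\frac1{16}\binom n5-\Theta(n^4),
\end{equation}
and $c_5\le\frac1{16}=0.0625$. \'Abrego conjectured that $c_5=\frac1{16}$
(see~\cite[Section~1.2]{GHJSV}). Subercaseaux, Mackey, Heule and
Martins~\cite{SMHM} further conjectured that the bound~\eqref{eq:upper} is exact
for every~$n$, and checked this for $n\le16$ with MaxSAT solvers.

The best lower bounds have come from the semidefinite method in Razborov's flag
algebras~\cite{Raz07}. Goaoc \emph{et al.}~\cite{GHJSV} obtained
$c_5\ge0.0608516$ from the order types of size~$8$. Choi, Lidick\'y, Kim and
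Joo~\cite{CLKJ} recently reached $c_5\ge0.062249116$ with those of size~$9$, and
report that size~$10$ is beyond their computational resources. Without a
computer, Mackey and Subercaseaux~\cite{MaSu24} proved that
$c_5\ge(5\sqrt5-11)/4\approx0.045$. Our main result establishes \'Abrego's
conjecture.

\begin{theorem}\label{t:main}
  Every set~$P$ of $n$ points in general position in the plane satisfies
  \[ \conv_5(P)\ge\frac1{16}\binom n5-3\binom n4. \]
  In particular, $c_5=\frac1{16}$.
\end{theorem}

\noindent
Together with~\eqref{eq:upper}, this gives
$\conv_5(n)=\frac1{16}\binom n5-\Theta(n^4)$. We do not obtain the exact formula
conjectured in~\cite{SMHM}. Applying Theorem~\ref{t:main} to a convergent
sequence, or in expectation to $n$ independent random points, and letting
$n\to\infty$, we solve the five-point version of Sylvester's problem for
arbitrary distributions.

\begin{coro}\label{c:main}
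  Every limit of order types~$\ell$ satisfies $\ell(\diamond_5)\ge\frac1{16}$.
  If $\mu$ is a Borel probability measure on~$\R^2$ that charges no line, then
  five points sampled independently from~$\mu$ are in convex position with
  probability at least~$\frac1{16}$.
\end{coro}

\noindent
Equality holds for any atom-free measure giving mass~$\frac12$ to each branch of
a hyperbola.

\paragraph{Points in triangles.}
A \emph{triangle} of~$P$ is a three-element subset~$T$. Let $\ins(T)$
and~$\out(T)$ be the numbers of points of $P\setminus T$ inside and outside its
convex hull. The sum $\sum_T\ins(T)$ counts the quadruples that are not in
convex position, so maximizing it is the rectilinear crossing number problem.
That problem is open, the current bounds being
$0.379972<c_4<0.380450$~\cite{ACF12,ADF20}. One of our two main tools is that
the problem has an exact answer if each triangle counts only the points on its
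smaller side.

\begin{theorem}\label{t:triangles}
  Every set of $2m$ points in general position in the plane satisfies
  \[ \sum_T\min\{\ins(T),\out(T)\}\le 2m\binom m3. \]
\end{theorem}

\noindent
The double chain attains this bound: it has $2m\binom m3$ non-convex quadruples,
and each of its triangles encloses at most $m-2$ points.

\paragraph{Minimizers.}
Subercaseaux \emph{et al.}~\cite{SMHM} found that the number of pentagons of the
double chain is matched by a second construction, which they call the pinwheel.
There are in fact many more minimizers, and they do not even share their density
of convex quadrilaterals.

\begin{proposition}\label{p:family}
  For every $q\in\left[\frac49,\frac12\right]$ there is a limit of order
  types~$\ell$ with $\ell(\diamond_5)=\frac1{16}$ and $\ell(\diamond_4)=q$.
\end{proposition}

\paragraph{Method.}
Up to lower-order terms, $\conv_5(P)-\frac1{16}\binom n5$ is the sum of a
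non-negative \emph{energy} and a multiple of $\conv_4(P)-\frac12\binom n4$
(Section~\ref{s:reduction}). The second term can be negative, and
Proposition~\ref{p:family} shows that it can cancel a positive energy exactly,
so the two must be compared without any loss. We compare each of them with a
third quantity, a weighted count of the triangles that enclose at least half
of~$P$. Theorem~\ref{t:triangles}, proved in Section~\ref{s:sampling}, shows
that a shortage of convex quadrilaterals forces such triangles. In
Section~\ref{s:sweep} we show that these triangles in turn force enough energy.
Proposition~\ref{p:family} is proved in Section~\ref{s:family}.

\section{From pentagons to triangles}\label{s:reduction}

Let $P$ be a set of $n$ points. We write $a^+=\max\{a,0\}$. The three lines
spanned by a triangle~$T$ cut the plane into seven regions: the interior, three
\emph{side regions}, which share a side with~$T$, and three \emph{corner
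regions}, which share only a vertex with~$T$. Let $\side(T)$ and $\cor(T)$ be
the total numbers of points of~$P$ in the side regions and in the corner
regions. Then
\[ \ins(T)+\side(T)+\cor(T)=n-3, \]
and a point forms a convex quadrilateral with~$T$ if and only if it lies in a
side region.

\subsection{A quadratic identity}

For a four-element subset~$Q$ of~$P$, set $g(Q)=1$ if $Q$ is in convex position
and $g(Q)=-1$ otherwise. Define
\[ G=\sum_Qg(Q)=2\conv_4(P)-\binom n4
   \quad\text{and}\quad
   h(T)=\sum_{x\in P\setminus T}g(T\cup\{x\})=\side(T)-\ins(T)-\cor(T), \]
so that $\sum_Th(T)=4G$. The following identity is an analogue of Goodman's
formula~\cite{Goo59}. Double countings of this kind, over the regions of a
triangle, are also the basis of~\cite{MaSu24}.

\begin{lemma}\label{l:identity}
  We have
  $32\conv_5(P)=2\binom n5+2(n-4)G+\sum_Th(T)^2-(n-3)\binom n3$.
\end{lemma}
\begin{proof}
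  Five points contain $5$, $3$ or~$1$ convex quadruples according as their
  convex hull has $5$, $4$ or~$3$ vertices. If $g_1,\dots,g_5$ are the values
  of~$g$ on their quadruples, then $\Sigma=g_1+\dots+g_5$ is therefore $5$, $1$
  or~$-3$, respectively. So
  \[ (\Sigma-1)(\Sigma+3)=2+2\sum_ig_i+\sum_{i\ne j}g_ig_j \]
  equals $32$ for a convex pentagon and $0$ otherwise. Sum this over all
  five-element subsets of~$P$. Each quadruple lies in $n-4$ of them. Two
  distinct quadruples of a five-element set meet in a triangle~$T$, and the
  products $g_ig_j$ associated with a given~$T$ add up to $h(T)^2-(n-3)$.
\end{proof}

\subsection{Flows and their energy}

A \emph{flow} on~$P$ is a function $\psi\colon P^2\to\R$ with
$\psi(a,b)=-\psi(b,a)$; no conservation law is required. Its \emph{energy}, and
its \emph{circulation} around a triangle~$T$ with vertices $a,b,c$ in
counter-clockwise order, are
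\[ \norm\psi^2=\sum_{\{a,b\}\subseteq P}\psi(a,b)^2
   \qquad\text{and}\qquad
   \psi(T)=\psi(a,b)+\psi(b,c)+\psi(c,a). \]

\begin{lemma}\label{l:flow}
  There is a flow~$\psi$ on~$P$ such that $\psi(T)=\frac12(h(T)+1)$ for every
  triangle~$T$, and $\sum_T\psi(T)^2=n\norm\psi^2$.
\end{lemma}
\begin{proof}
  Let $s(a,b)$ be the number of points of~$P$ to the left of the directed
  line~$ab$ minus the number to its right. In the circulation $s(T)$, an
  interior point contributes~$3$, a point of a side region~$1$, a point of a
  corner region~$-1$, and each vertex~$1$. Thus
  \[ s(T)=3\ins(T)+\side(T)-\cor(T)+3. \]
  Next, rotate $P$ so that its points have distinct abscissae. If $a$ has
  smaller abscissa than~$b$, consider the points whose abscissa lies strictly
  between those of $a$ and~$b$, and let $D(a,b)$ be the number of them above the
  segment~$ab$ minus the number below. Extend $D$ to a flow. In $D(T)$, an
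  interior point contributes~$2$, the vertex with the middle abscissa
  contributes~$1$, and every other point contributes~$0$. So
  $D(T)=2\ins(T)+1$, and $\psi_0=\frac12s-D$ has the required circulations.

  Set $f(a)=\frac1n\sum_b\psi_0(a,b)$ and $\psi(a,b)=\psi_0(a,b)-f(a)+f(b)$.
  The circulations are unchanged. Since $\sum_bf(b)=0$, we have
  $\sum_b\psi(a,b)=0$ for every~$a$. The cross terms therefore vanish in the
  expansion of the square below, and
  \[ 6\sum_T\psi(T)^2=\sum_{(a,b,c)\in P^3}\pth{\psi(a,b)+\psi(b,c)+\psi(c,a)}^2
     =3n\sum_{(a,b)\in P^2}\psi(a,b)^2=6n\norm\psi^2. \qedhere \]
\end{proof}

For this flow, $\sum_Th(T)^2=4n\norm\psi^2-8G-\binom n3$, so
Lemma~\ref{l:identity} becomes
\begin{equation}\label{eq:identity}
  32\conv_5(P)=2\binom n5+4n\norm\psi^2+2(n-8)G-(n-2)\binom n3.
\end{equation}
Our second main tool is a lower bound on the energy.

\begin{theorem}\label{t:energy}
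  Let $P$ be a set of $2m$ points, and let $\psi$ be a flow on~$P$ with
  $\psi(T)=\frac12(h(T)+1)$ for every triangle~$T$. Then
  \[ \norm\psi^2\ge\sum_{T\colon\ins(T)\ge m}\pth{2\ins(T)-2m-1}. \]
\end{theorem}

\subsection{Proof of the main theorem}

We postpone the proofs of Theorems~\ref{t:triangles} and~\ref{t:energy}, and
first combine them.

\begin{proof}[Proof of Theorem~\ref{t:main}]
  For $n<8$ the claimed bound is not positive. Suppose that $n=2m\ge8$, and set
  \[ W=\sum_T\pth{\ins(T)-\out(T)}^+=\sum_T\pth{2\ins(T)-2m+3}^+. \]
  The number of non-convex quadruples is
  $\sum_T\ins(T)=W+\sum_T\min\{\ins(T),\out(T)\}$. So
  Theorem~\ref{t:triangles} gives
  \[ G=\binom n4-2\sum_T\ins(T)\ge\binom{2m}4-4m\binom m3-2W=\binom m2-2W\ge-2W. \]
  Let $\psi$ be the flow of Lemma~\ref{l:flow}. Each triangle contributes at
  most $4$ more to~$W$ than to the sum in Theorem~\ref{t:energy}, so
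  $\norm\psi^2\ge W-4\binom n3$. Consequently,
  \[ 4n\norm\psi^2+2(n-8)G\ge2(n-8)\pth{2\norm\psi^2+G}\ge-16(n-8)\binom n3. \]
  By~\eqref{eq:identity}, we get
  $32\conv_5(P)\ge2\binom n5-17(n-3)\binom n3$, that is,
  \[ \conv_5(P)\ge\frac1{16}\binom n5-\frac{17}8\binom n4. \]
  If $n\ge9$ is odd, we delete one point and obtain
  \[ \conv_5(P)\ge\frac1{16}\binom{n-1}5-\frac{17}8\binom{n-1}4
     =\frac1{16}\binom n5-\frac{35}{16}\binom{n-1}4. \]
  This proves the inequality, and $c_5=\frac1{16}$ follows
  from~\eqref{eq:upper}.
\end{proof}

\section{Triangles and random samples}\label{s:sampling}

We now prove Theorem~\ref{t:triangles}. Let $P$ be a set of $n$ points with
distinct abscissae. Let $e_k$ be the number of \emph{$k$-edges} of~$P$, that is,
of ordered pairs $(a,b)$ of distinct points with exactly $k$ points of~$P$ to
the right of the directed line~$ab$.

\subsection{An inequality for \texorpdfstring{$k$}{k}-edges}

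We use the sampling technique of Clarkson and Shor~\cite{ClSh89}, but we treat
the sampling probability as a formal variable and compare coefficients.
Polynomial identities for convex polygons counted by their interior points are
studied by Huemer \emph{et al.}~\cite{HOPTV}. The observation we need here is
that the number of hull vertices \emph{in excess of four} counts configurations
of exactly five points.

\begin{lemma}\label{l:sampling}
  For every integer $K$ with $0\le K\le n-3$,
  \[ \sum_{k=0}^K\binom{K-k+2}2e_k+\sum_T\pth{K+1-\out(T)}^+\ge4\binom{K+4}4. \]
\end{lemma}
\begin{proof}
  Let $x\in(0,1)$, and form $R\subseteq P$ by keeping each point independently
  with probability $1-x$. Let $H$ be the number of ordered pairs $(a,b)$ of
  distinct points of~$R$ with no point of~$R$ to the right of~$ab$. Thus $H$ is
  the number of vertices of the convex hull of~$R$ if $|R|\ge2$, and $H=0$
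  otherwise. We have
  \[ \Ex H=(1-x)^2\sum_ke_kx^k
     \qquad\text{and}\qquad
     \Prob(H=3)=(1-x)^3\sum_Tx^{\out(T)}. \]

  Consider a tuple $(v,a,b,c,d)$ of five distinct points of~$P$. A point of~$P$
  \emph{conflicts} with it if its abscissa is smaller than that of~$v$, or if it
  lies strictly to the right of one of the directed lines $ab$, $bc$, $cd$. Let
  $q_k$ be the number of tuples that conflict with exactly $k$ points of~$P$,
  none of which belongs to the tuple. A tuple of points of~$R$ has no conflict
  in~$R$ exactly when $v$ is the leftmost point of~$R$ and $a,b,c,d$ are
  consecutive vertices of the convex hull of~$R$, in counter-clockwise order.
  The hull vertices other than the leftmost one form a path, so there are
  $(H-4)^+$ such tuples. Therefore
  \[ \Ex (H-4)^+=(1-x)^5\sum_kq_kx^k. \]

  On the other hand, $(H-4)^+=H-4+\mathbf 1_{\{H=3\}}$ unless $|R|\le2$. The
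  probability of each sample with $|R|\le2$ is a polynomial divisible
  by~$x^{n-2}$. Taking expectations, we obtain the congruence of polynomials
  \[ (1-x)^5\sum_kq_kx^k\equiv(1-x)^2\sum_ke_kx^k-4+(1-x)^3\sum_Tx^{\out(T)}
     \pmod{x^{n-2}}. \]
  Divide by $(1-x)^5$ in the ring of formal power series and compare the
  coefficients of~$x^K$:
  \[ q_K=\sum_{k=0}^K\binom{K-k+2}2e_k-4\binom{K+4}4+\sum_T\pth{K+1-\out(T)}^+. \]
  The lemma follows because $q_K\ge0$.
\end{proof}

\subsection{Counting the smaller sides}

We pass from $k$-edges to quadruples by the double counting of Lov\'asz,
Vesztergombi, Wagner and Welzl~\cite{LVWW04} and of \'Abrego and
Fern\'andez-Merchant~\cite{AbFe05}.

\begin{proof}[Proof of Theorem~\ref{t:triangles}]
  If $m\le2$, every term of the sum is zero, so let $n=2m\ge6$. Set
  $I=\sum_T\ins(T)$ and $W=\sum_T(\ins(T)-\out(T))^+$. The sum to be bounded is
  $I-W$.

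  Count the ways to choose two points of~$P$ and then two further points
  separated by the line through the first two. A convex quadruple is counted
  twice and a non-convex one three times. A line with $k$ points on one side
  accounts for $k(2m-2-k)=(m-1)^2-(m-1-k)^2$ choices. Hence
  \begin{equation}\label{eq:kedges}
    2\binom{2m}4+I=(m-1)^2\binom{2m}2-\sum_{k=0}^{m-2}(m-1-k)^2e_k.
  \end{equation}
  Now add the inequalities of Lemma~\ref{l:sampling} for $K=m-2$ and $K=m-3$.
  Since $\binom{m-k}2+\binom{m-k-1}2=(m-1-k)^2$ and
  \[ \pth{m-1-\out(T)}^++\pth{m-2-\out(T)}^+=\pth{2m-3-2\out(T)}^+
     =\pth{\ins(T)-\out(T)}^+, \]
  we obtain
  \[ \sum_{k=0}^{m-2}(m-1-k)^2e_k+W\ge4\binom{m+2}4+4\binom{m+1}4
     =\frac{m^2(m^2-1)}3. \]
  With~\eqref{eq:kedges}, this yields
  \[ I-W\le(m-1)^2\binom{2m}2-2\binom{2m}4-\frac{m^2(m^2-1)}3=2m\binom m3.
     \qedhere \]
\end{proof}

\section{Heavy triangles force energy}\label{s:sweep}

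This section proves Theorem~\ref{t:energy}. A triangle that encloses half of the
points has negative circulation. Adding~$1$ to the flow along its three sides
therefore releases energy, enough to cover its term in Theorem~\ref{t:energy}.
However, this also changes the circulation around every triangle that shares a
side with it. We compensate by a second kind of move, on triangles that have
half of the points in one side region, and we schedule all moves by a sweep.

\subsection{An inductive statement}

Fix a positive integer~$m$, which stays the same throughout the section. Let $P$
be a set of \emph{at most} $2m$ points. A triangle~$T$ of~$P$ is \emph{heavy} if
$\ins(T)\ge m$, and \emph{wide} if one of its three side regions contains at
least $m$ points of~$P$. No triangle is both. Given a flow~$\psi$ on~$P$, define
the \emph{defect} of a heavy or wide triangle by
\begin{equation}\label{eq:defect}
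  d(T)=\begin{cases}
    \psi(T)+\ins(T)+\cor(T)-m+1 & \text{if $T$ is heavy,}\\
    -\psi(T)+\side(T)-m+2 & \text{if $T$ is wide.}
  \end{cases}
\end{equation}

\begin{proposition}\label{p:induction}
  For every set~$P$ of at most $2m$ points and every flow~$\psi$ on~$P$,
  \[ \norm\psi^2+2\sum_{T\text{ heavy or wide}}d(T)^+
     \ge\sum_{T\text{ heavy}}\pth{2\ins(T)-2m-1}. \]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:energy}]
  When $|P|=2m$, we have
  \[ \tfrac12\pth{h(T)+1}=m-1-\ins(T)-\cor(T)=\side(T)-m+2. \]
  So all defects vanish, and Proposition~\ref{p:induction} gives the theorem.
\end{proof}

We prove Proposition~\ref{p:induction} by deleting the points one at a time. Let
$|P|\ge3$, let $v$ be a vertex of the convex hull of~$P$, and set
$P'=P\setminus\{v\}$. We construct a flow $\psi'$ on~$P'$ in
Section~\ref{s:rules}, estimate its energy in Section~\ref{s:release} and its
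defects in Section~\ref{s:triples}, and conclude in Section~\ref{s:conclude}.

\subsection{The sweep}\label{s:rules}

\paragraph{Coordinates.}
Place $v$ at the origin with $P'$ in the half-plane $\{Y<0\}$, and apply the
projective map $(X,Y)\mapsto(-X/Y,-1/Y)$, which preserves orientations on this
half-plane. The lines through~$v$ become vertical, and $v$ now lies infinitely
far above~$P'$. For $x,y\in P'$, write $x<y$ if $x$ has the smaller abscissa.
This holds exactly when $v,x,y$ are in counter-clockwise order. Whenever we
write a pair of points of~$P'$ as~$xy$, we assume that $x<y$. The position of a
third point $z\in P'$ relative to the triangle $vxy$ is as follows.
\begin{center}
  \begin{tabular}{l|cc}
    & $x<z<y$ & $z<x$ or $z>y$\\ \hline
    $z$ above the line $xy$ & interior & side region\\
    $z$ below the line $xy$ & side region & corner region
  \end{tabular}
\end{center}

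Choose a vertical line~$L$ that has at most $m$ points of~$P'$ on each side, and
that contains no point of~$P'$ and no intersection point of two lines spanned
by~$P'$. A point of~$P'$ is \emph{western} if it is to the left of~$L$, and
\emph{eastern} otherwise. A pair is \emph{western} or \emph{eastern} if both its
points are, and \emph{mixed} otherwise. If $vxy$ is heavy, then at least $m+2$
points $z\in P'$ satisfy $x\le z\le y$, so the pair $xy$ is mixed.

\paragraph{The state.}
We process the pairs of~$P'$ one by one, in the order in which their lines
meet~$L$ from bottom to top. Along the way we modify a flow~$\varphi$ on~$P$,
which is initially~$\psi$. The \emph{partners} of a western point~$x$ are the
points $z>x$, and those of an eastern point~$x$ are the points $z<x$. At any
time, let $N(x)$ be the number of partners~$z$ of~$x$ for which $\{x,z\}$ has
not yet been processed, and let
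\[ r(x)=\begin{cases}
     \varphi(v,x) & \text{if $x$ is western,}\\
     \varphi(x,v) & \text{if $x$ is eastern.}
   \end{cases} \]
The point~$x$ is \emph{alive} if $r(x)+N(x)\ge m$, and \emph{dead} otherwise.
When we discuss the processing of a pair, all these quantities are taken just
before it is processed.

The pairs formed by a western point with its partners are processed by
increasing slope, and those of an eastern point by decreasing slope. This has
two consequences when the pair $xy$ is processed.
\begin{itemize}
\item[(N1)] If $xy$ is mixed, then $N(x)$ and $N(y)$ are both at least
  $\ins(vxy)$, since both count every interior point of~$vxy$.
\item[(N2)] If $xy$ is western, then $N(y)$ is the number of points $z>y$ above
  the line~$xy$. These are the points of one side region of~$vxy$.
  Symmetrically, if $xy$ is eastern, then $N(x)$ is the number of points $z<x$
  above the line~$xy$.
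\end{itemize}

\paragraph{The rules.}
The pair $xy$ is processed as follows. Every change to~$\varphi$ is made so that
it stays antisymmetric.
\begin{itemize}
\item[(R1)] If $vxy$ is heavy and both $x$ and~$y$ are alive, add $1$ to each of
  $r(x)$, $r(y)$ and $\varphi(x,y)$.
\item[(R2)] If $xy$ is western, $y$ is alive and $N(y)\ge m$, subtract $1$ from
  each of $r(x)$ and $\varphi(x,y)$.
\item[(R3)] If $xy$ is eastern, $x$ is alive and $N(x)\ge m$, subtract $1$ from
  each of $r(y)$ and $\varphi(x,y)$.
\item[(R4)] If $vxy$ is heavy and $x$ or $y$ is dead, choose one dead point
  $z\in\{x,y\}$ and add $1$ to~$r(z)$.
\end{itemize}
The four cases are mutually exclusive. If none applies, $\varphi$ is unchanged.
We say that $xy$ \emph{fires} if (R1), (R2) or~(R3) applies. When all pairs have
been processed, let $\psi'$ be the restriction of~$\varphi$ to~$P'$.

We record three properties of the rules.
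\begin{itemize}
\item[(P1)] For each point~$x$, both $N(x)$ and $r(x)+N(x)$ are non-increasing
  in time. Indeed, $r(x)$ changes only when a pair formed by~$x$ and a partner
  is processed, and then $r(x)$ grows by at most~$1$ while $N(x)$ falls by~$1$.
  In particular, a point that is alive was alive at all earlier times.
\item[(P2)] If $xy$ fires, then $vxy$ is heavy or, by~(N2), wide. In both cases
  at least $m$ points of~$P'$ lie above the line~$xy$, so fewer than $m$ lie
  below it.
\item[(P3)] Reflecting the plane in~$L$ and negating all flows exchanges west
  and east, and (R2) and~(R3). It preserves $r$, $N$, the order of the pairs,
  all circulations and all defects.
\end{itemize}

\subsection{The energy released by the sweep}\label{s:release}

Let $e=xy$ be a pair that fires. Its \emph{balance}~$b_e$, which varies in time,
and its \emph{spare points} are defined by the following table.
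\begin{center}
  \begin{tabular}{l|c|l}
    $e=xy$ & balance $b_e$ & spare points\\ \hline
    mixed & $-r(x)-r(y)$ & the points in corner regions of $vxy$\\
    western & $r(x)-r(y)$ & the points $z<y$ in side regions of $vxy$\\
    eastern & $r(y)-r(x)$ & the points $z>x$ in side regions of $vxy$
  \end{tabular}
\end{center}
The circulation of~$\varphi$ around $vxy$ is $\varphi(x,y)-b_e$ if $e$ is mixed,
and $\varphi(x,y)+b_e$ otherwise.

For $z\in P'\setminus e$, take the total change in~$b_e$ caused by those of the
two pairs $\{x,z\}$ and $\{y,z\}$ that fire before~$e$, and add~$1$ if $z$ is a
spare point of~$e$. Call the result the \emph{credit} $\delta(e,z)$. For a
triangle~$S$ of~$P'$, let $\delta(S)$ be the sum of $\delta(e,z)$ over the pairs
$e\subset S$ that fire, where $z$ is the third point of~$S$.

\begin{lemma}\label{l:release}
  We have
  \[ \norm\psi^2-\norm{\psi'}^2\ge
     \sum_{\substack{T\ni v\\ \text{heavy}}}\pth{2\ins(T)-2m-1}
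     -2\sum_{\substack{T\ni v\\ \text{heavy or wide}}}d(T)^+
     +2\sum_{S\subseteq P',\ |S|=3}\delta(S). \]
\end{lemma}
\begin{proof}
  We bound from below the decrease of $\norm\varphi^2$ when a pair $e=xy$ is
  processed. Let $T=\{v,x,y\}$, and note that $\varphi(x,y)=\psi(x,y)$ until
  then.

  If (R4) applies with the dead point~$z$, then $r(z)<m-N(z)\le m-\ins(T)$
  by~(N1). The energy decreases by $-2r(z)-1\ge2\ins(T)-2m-1$.

  Suppose now that $e$ fires. Let $b_e^0$ be the initial value of~$b_e$, let
  $p_e$ be the number of spare points of~$e$, and set
  $\delta_e=\sum_z\delta(e,z)$. The pairs that fired earlier have changed $b_e$
  by $\delta_e-p_e$ in total. Any other change comes from~(R4). Every point that
  appears with a minus sign in~$b_e$ is alive, so by~(P1) it has never been
  chosen in~(R4). Hence, when $e$ is processed,
  \begin{equation}\label{eq:balance}
    b_e\ge b_e^0+\delta_e-p_e.
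  \end{equation}

  If $e$ is mixed, then $T$ is heavy, $\psi(T)=\psi(x,y)-b_e^0$ and
  $p_e=\cor(T)$. By~\eqref{eq:balance} and~\eqref{eq:defect}, the energy
  decreases by
  \begin{align*}
    -2\pth{r(x)+r(y)+\psi(x,y)}-3
    &\ge-2\psi(T)+2\delta_e-2\cor(T)-3\\
    &=\pth{2\ins(T)-2m-1}-2d(T)+2\delta_e.
  \end{align*}

  If $e$ is western, then $T$ is wide and $\psi(T)=\psi(x,y)+b_e^0$. By~(N2), we
  have $p_e=\side(T)-N(y)$. Since $y$ is alive, the energy decreases by
  \begin{align*}
    2\pth{r(x)+\psi(x,y)}-2
    &=2\pth{\psi(x,y)+b_e+r(y)}-2\\
    &\ge2\pth{\psi(T)+\delta_e-\side(T)+N(y)+r(y)}-2\\
    &\ge2\pth{\psi(T)-\side(T)+m}+2\delta_e-2\\
    &\ge-2d(T)+2\delta_e.
  \end{align*}
  By~(P3), the same bound holds if $e$ is eastern.

  Every heavy triangle with vertex~$v$ is handled by (R1) or~(R4). The sum
  of~$\delta_e$ over the pairs that fire is $\sum_S\delta(S)$. Finally,
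  $\norm{\psi'}^2$ is at most the final value of $\norm\varphi^2$. Adding up the
  decreases proves the lemma.
\end{proof}

\subsection{The credit of a triangle}\label{s:triples}

Since $v$ is interior to no triangle, a triangle of~$P'$ is heavy in~$P'$ if and
only if it is heavy in~$P$. A triangle that is wide in~$P'$ is also wide in~$P$.
For a heavy or wide triangle~$S$ of~$P'$, let $d'(S)$ be its defect with respect
to $P'$ and~$\psi'$. We keep the notation $d(S)$ for its defect with respect to
$P$ and~$\psi$.

\begin{lemma}\label{l:triples}
  Every triangle~$S$ of~$P'$ satisfies $\delta(S)\ge0$. If $S$ is heavy or wide
  in~$P'$, then moreover $d'(S)\le d(S)+\delta(S)$.
\end{lemma}
\begin{proof}
  Let $S=\{x,y,z\}$ with $x<y<z$. By~(P3), we may assume that $x$ and~$y$ are
  western. Call $S$ a \emph{cup} if $y$ is below the line~$xz$, and a \emph{cap}
  otherwise. Let $\alpha,\beta,\gamma\in\{0,1\}$ indicate whether $xy$, $xz$,
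  $yz$ fire, respectively.

  A western pair that fires lowers $r$ at its left point and leaves it unchanged
  at its right point. A mixed pair that fires raises $r$ at both of its points.
  The definition of the credits thus gives the table below. Its third column is
  the order in which the three pairs are processed, and each credit is the value
  it takes if its pair fires.
  \begin{center}
    \begin{tabular}{c|l|c|ccc}
      case & position & order & $\delta(xy,z)$ & $\delta(xz,y)$ & $\delta(yz,x)$\\ \hline
      1 & $z$ western, cup & $xy,\ xz,\ yz$ & $0$ & $1-\alpha$ & $1$\\
      2 & $z$ western, cap & $yz,\ xz,\ xy$ & $\gamma-\beta$ & $0$ & $0$\\
      3 & $z$ eastern, cup & $xy,\ yz,\ xz$ & $0$ & $\alpha-\gamma$ & $0$\\
      4 & $z$ eastern, cap & $xz,\ yz,\ xy$ & $\beta-\gamma$ & $0$ & $1-\beta$
    \end{tabular}
  \end{center}
  The three constants~$1$ are the only contributions of spare points.

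  In case~2, if $xz$ fires, then $z$ is alive and $N(z)\ge m$ at that time.
  By~(P1), the same was true when $yz$ was processed, so $yz$ fired. In case~3,
  if $yz$ fires, then $y$ is alive and, by~(N1), $N(y)\ge m$. The same was true
  when $xy$ was processed, so $xy$ fired. Thus
  \begin{equation}\label{eq:implications}
    \beta\le\gamma\ \text{ in case~2},\qquad\text{and}\qquad
    \gamma\le\alpha\ \text{ in case~3}.
  \end{equation}
  In the four cases, $\delta(S)$ equals respectively
  \[ \beta(1-\alpha)+\gamma,\qquad \alpha(\gamma-\beta),\qquad
     \beta(\alpha-\gamma),\qquad \alpha(\beta-\gamma)+\gamma(1-\beta). \]
  The first is non-negative, and so are the next two
  by~\eqref{eq:implications}. The last is $\gamma(1-\beta)$ if $\alpha=0$, and
  $\beta(1-\gamma)$ if $\alpha=1$. So $\delta(S)\ge0$.

  \medskip
  We turn to the defects. Set $\sigma=-1$ if $z$ is western and $\sigma=1$ if
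  $z$ is eastern. The values of $\psi'-\psi$ on $(x,y)$, $(x,z)$ and $(y,z)$ are
  $-\alpha$, $\sigma\beta$ and $\sigma\gamma$.

  Suppose first that $S$ is a cup. Its counter-clockwise order is $x,y,z$, so
  \[ \psi'(S)-\psi(S)=-\alpha+\sigma(\gamma-\beta). \]
  The point~$v$ lies in a side region of~$S$, so its deletion lowers $\side(S)$
  by~$1$ and changes neither $\ins(S)$ nor~$\cor(S)$.
  \begin{itemize}
  \item If $S$ is heavy, its interior points lie below the line~$xz$, so
    $\beta=0$ by~(P2). Then $d'(S)-d(S)=-\alpha+\sigma\gamma\le0$, where in
    case~3 we use~\eqref{eq:implications}.
  \item If $S$ is wide, then $d'(S)-d(S)=\alpha-1-\sigma(\gamma-\beta)$. In
    case~1 this is at most $\gamma\le\delta(S)$. In case~3 it equals
    $\alpha+\beta-\gamma-1$. This is positive only if $\alpha=\beta=1$ and
    $\gamma=0$, and then it equals $1=\delta(S)$.
  \end{itemize}

  Suppose next that $S$ is a cap. Its counter-clockwise order is $x,z,y$, so
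  \[ \psi'(S)-\psi(S)=\alpha-\sigma(\gamma-\beta). \]
  The point~$v$ lies in a corner region of~$S$, so its deletion lowers $\cor(S)$
  by~$1$ and changes neither $\ins(S)$ nor~$\side(S)$.
  \begin{itemize}
  \item If $S$ is heavy, its interior points lie below the lines $xy$ and~$yz$,
    so $\alpha=\gamma=0$ by~(P2). Then $d'(S)-d(S)=\sigma\beta-1\le0$.
  \item If $S$ is wide, then $d'(S)-d(S)=-\alpha+\sigma(\gamma-\beta)$. In
    case~2 this is at most~$0$ by~\eqref{eq:implications}. In case~4 it equals
    $\gamma-\alpha-\beta$. This is positive only if $\gamma=1$ and
    $\alpha=\beta=0$, and then it equals $1=\delta(S)$.
  \end{itemize}
  Since $\delta(S)\ge0$, we have $d'(S)-d(S)\le\delta(S)$ in all cases.
\end{proof}

\subsection{Completing the induction}\label{s:conclude}

\begin{proof}[Proof of Proposition~\ref{p:induction}]
  We use induction on~$|P|$. If $|P|\le2$, there is no triangle and the
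  statement is trivial. Otherwise, define $v$, $P'$ and~$\psi'$ as above.
  Lemma~\ref{l:triples} shows that all $\delta(S)$ are non-negative, and that
  $d'(S)^+\le d(S)^++\delta(S)$ for every heavy or wide triangle~$S$ of~$P'$.
  The induction hypothesis for $P'$ and~$\psi'$ therefore implies that
  \[ \norm{\psi'}^2\ge
     \sum_{\substack{T\not\ni v\\ \text{heavy}}}\pth{2\ins(T)-2m-1}
     -2\sum_{\substack{T\not\ni v\\ \text{heavy or wide}}}d(T)^+
     -2\sum_{S\subseteq P',\ |S|=3}\delta(S), \]
  where ``heavy'' and ``wide'' refer to~$P$. When we add the inequality of
  Lemma~\ref{l:release}, the credits cancel and we obtain the statement for $P$
  and~$\psi$.
\end{proof}

\noindent
This completes the proof of Theorem~\ref{t:energy}, and hence that of
Theorem~\ref{t:main}.

\section{A continuum of minimizers}\label{s:family}

We prove Proposition~\ref{p:family} by placing three flattened double chains
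along three concurrent lines.

\paragraph{The construction.}
Fix positive integers $m_1,m_2,m_3$ with sum~$m$. Choose $\varepsilon>0$ small
in terms of~$m$, and then $\eta>0$ small in terms of~$\varepsilon$. For
$i\in\{1,2,3\}$, consider the two \emph{clusters}
\[ A_i=\left\{\pth{1+\varepsilon s,\ \eta\sqrt s}: 1\le s\le m_i\right\}
   \qquad\text{and}\qquad
   B_i=\left\{\pth{-\tfrac13-\varepsilon s,\ -\eta\sqrt s}: 1\le s\le m_i\right\}, \]
where $s$ ranges over the integers, and set $C_i=A_i\cup B_i$. Every line
through two points of one cluster has larger slope than every line joining the
two clusters. So a triple of~$C_i$ is a cup if it has $0$ or~$2$ points
in~$A_i$, and a cap otherwise. It follows that $C_i$ is a double chain: a
quadruple of~$C_i$ is in convex position unless it has exactly three points in
one cluster. It also follows that four points of~$C_i$ form a convex or concave
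chain, in the order of their abscissae, if and only if they lie in one cluster.

Now rotate $C_i$ by the angle $2\pi(i-1)/3$ about the origin, and let $L_i$ be
the image of the horizontal axis under this rotation. Let
$P=C_1\cup C_2\cup C_3$. A subset of~$P$ has \emph{type} $(k_1,k_2,k_3)$ if it
has $k_i$ points in~$C_i$. A pair in~$C_i$ is \emph{split} if it meets both
clusters. Our choice of $\varepsilon$ and~$\eta$ gives the following three
facts.
\begin{itemize}
\item[(a)] A set with at least three points in~$C_i$, and some points elsewhere,
  is in convex position if and only if the other points lie on one side
  of~$L_i$, the points in~$C_i$ form a chain bulging away from that side, and
  the two ends of this chain are in convex position together with the other
  points.
\item[(b)] A pair in~$C_i$ and a pair in~$C_j$, where $i\ne j$, form a convex
  quadrilateral if and only if both are split or neither is.
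\item[(c)] If $\{i,j,k\}=\{1,2,3\}$, then $B_k$ lies inside every triangle
  formed by the origin, a point of~$A_i$ and a point of~$A_j$. Every line
  through a point of~$A_j$ and a point of~$B_k$ separates $A_i$ from~$B_i$.
\end{itemize}

\begin{lemma}\label{l:family}
  We have $\conv_5(P)=2\binom m5$ and
  $\conv_4(P)=\frac12\binom{2m}4-m\,m_1m_2m_3+O(m^3)$.
\end{lemma}
\begin{proof}
  We show that there are $2\binom{m_1}{k_1}\binom{m_2}{k_2}\binom{m_3}{k_3}$
  convex pentagons of type $(k_1,k_2,k_3)$. The first formula then follows from
  Vandermonde's identity. Up to renaming the indices, there are five types.
  \begin{itemize}
  \item Type $(5,0,0)$. The convex pentagons are those contained in one cluster.
  \item Type $(4,1,0)$. By~(a), the four points lie in one cluster. Each such
    quadruple is completed by exactly the $m_2$ points of~$C_2$ on the
    appropriate side of~$L_1$.
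  \item Type $(3,2,0)$. By~(a), the pair is not split, so by~(b) the triple lies
    in one cluster. Each such triple is completed by exactly the $\binom{m_2}2$
    pairs on the appropriate side of~$L_1$.
  \item Type $(3,1,1)$. By~(a), the two single points lie on one side of~$L_1$,
    so they come from $A_2$ and~$B_3$, or from $B_2$ and~$A_3$. By~(c), the
    triple must then lie in one cluster. Each such triple is completed by
    exactly the $m_2m_3$ choices on the appropriate side of~$L_1$.
  \item Type $(2,2,1)$. If both pairs are split, then~(c) shows that one of the
    five points lies in the convex hull of the others. So by~(b) neither pair is
    split. The two pairs are then very short segments, and the set is in convex
    position if and only if the line of each has the remaining three points on
    one side. For each of the $2m_3$ points of~$C_3$, this selects one cluster
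    of~$C_1$ and one cluster of~$C_2$.
  \end{itemize}

  Now consider quadruples. Up to $O(m^3)$, half of the quadruples of type
  $(4,0,0)$ are convex. The same holds for type $(3,1,0)$ by~(a), and for type
  $(2,2,0)$ by~(b). A quadruple of type $(2,1,1)$ whose pair is not split is
  convex if and only if its other two points lie on one side of~$L_1$, which
  again happens half of the time. If the pair is split, then by~(c) the
  quadruple can be convex only if the other two points lie in $B_2$ and~$B_3$,
  and in that case its two diagonals do cross. So only a quarter of these
  $4m_1^2m_2m_3$ quadruples are convex. The total shortfall is
  $m_1m_2m_3(m_1+m_2+m_3)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:family}]
  Let $\lambda_1,\lambda_2,\lambda_3\ge0$ have sum~$1$, and let $m\to\infty$
  with $m_i/m\to\lambda_i$. There are countably many order types, so a
  subsequence of the sets~$P$ converges to some limit~$\ell$. By
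  Lemma~\ref{l:family},
  \[ \ell(\diamond_5)=\frac1{16}\qquad\text{and}\qquad
     \ell(\diamond_4)=\frac12-\frac32\lambda_1\lambda_2\lambda_3. \]
  The product $\lambda_1\lambda_2\lambda_3$ takes every value in
  $\left[0,\frac1{27}\right]$, so $\ell(\diamond_4)$ takes every value in
  $\left[\frac49,\frac12\right]$.
\end{proof}

\end{document}
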